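\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\idem}{\mathbf{e}}
\newcommand{\mat}[4]{\big(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\big)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\NP}{NP}
\DeclareMathOperator{\LB}{LB}
\DeclareMathOperator{\UB}{UB}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
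\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The sharp radius in the Halo conjecture for $\GL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Halo conjecture on the annulus $0<v(T)<\min(1,1/(em))$, where $m$ measures the multiplicity of the supersingular mod $p$ eigensystems in weight at most $p+1$ and $e$ is the ramification index of the tame character. We also show that this radius is attained.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the width of the boundary region over which the eigencurve has the simple shape predicted by Coleman--Mazur \cite{CM} and Buzzard--Kilford \cite{BK}. Let $p$ be an odd prime, let $v(p)=1$, and let $\omega$ be the Teichm\"uller character. Weight space is a union of discs indexed by $k\in\Z/(p-1)$. The $k$-th disc consists of the characters $\kappa$ of $\Z_p^\times$ that agree with $\omega^k$ on roots of unity, and has the coordinate $T=\kappa(\exp p)-1$. The character $x\mapsto x^r$ corresponds to modular forms of weight $r+2$.

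Fix $N$ prime to $p$ and a character $\chi$ modulo $N$, and let $e$ be the ramification index of $\Q_p(\chi)$. If $p=3$ we assume that $\Gamma_0(N)$ has no element of order $3$. This holds after replacing $N$ by $2N$, which only enlarges the eigencurve. The cuspidal eigencurve $\mX$ of tame level $N$ and character $\chi$ is a finite disjoint union of curves $\mX_\fm$, where $\fm=(a_\ell)_{\ell\ne p}$ is a system of eigenvalues in $\overline{\F}_p$ for the operators $T_\ell$ (meaning $U_\ell$ if $\ell\mid N$). The curve $\mX_\fm$ lies over a single disc. Its $U_p$-slopes are those of the Newton polygon $\NP_T$ of the characteristic series
\[
P_\fm(T,X)\in\mO_0[\![T,X]\!],
\]
where $\mO_0$ is a finite unramified extension of $\Z_p[\chi]$ (see \cite{CM,Bu}).

The \emph{Halo conjecture} \cite[Conjecture 1.2]{LWX} makes three assertions about a sufficiently thin annulus $0<v(T)<R$.
\begin{enumerate}
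\item Above it, the eigencurve is a disjoint union of finite flat covers.
\item The \emph{slope ratio} $v(a_p)/v(T)$ is constant on each cover.
\item These ratios, with multiplicity, form finitely many arithmetic progressions.
\end{enumerate}
Liu--Wan--Xiao \cite{LWX} proved this for definite quaternion algebras, and Diao--Yao \cite{DY} proved it for $\GL_2$, with
\begin{equation}\label{eq:old}
R=\frac{8}{(p-1)(p+1)^2t+8}.
\end{equation}
Here $t$ is one sixth of the index of the tame level in $\mathrm{PSL}_2(\Z)$.

We define the \emph{halo radius} $R(\fm)$ as the largest $R\le1$ such that $\NP_T/v(T)$ is independent of $T$ for $0<v(T)<R$. Call $\fm$ \emph{supersingular} if its Galois representation $\bar\rho$ is irreducible on a decomposition group at $p$. Write $\fm(b)=(\ell^ba_\ell)$. If $\fm$ is not supersingular, put $m=0$. Otherwise put
\[
m_0=\max_{b,\ 0\le r\le p-1}\dim S_{r+2}(N,\chi)_{\fm(b)},
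\]
and let $m=m_0$, unless a twist of $\fm$ occurs in weight $3$ or $p$, in which case let $m=2m_0$. This exception cannot arise when $\chi$ is even. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $\fm$ we have
\[
R(\fm)\ \ge\ \min\Big(1,\frac1{em}\Big),
\]
and assertions (1) and (2) hold for $\mX_\fm$ on the annulus of this radius. If $c$ is the least number of the form $p^a(p-1)$, $a\ge0$, with $c\ge em$, then the positive slope ratios form finitely many arithmetic progressions of common difference $(p-1)c$.
\end{theorem}

The bound cannot be improved in general.

\begin{theorem}\label{thm:sharp}
\begin{enumerate}
\item Let $p=59$. There are triples $(N,\chi,\fm)$ with $m=1$, with $e$ arbitrarily large, and with $R(\fm)=1/(em)$. There are also systems $\fm$ of level $\Gamma_0(\ell^2)$ and trivial character, with $m$ arbitrarily large, such that
\[
\frac1m\le R(\fm)\le\frac{59}{58}\cdot\frac1m .
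\]
\item For every $p\ge11$ there is a constant $C_p$ such that $R(\fm)\le C_p/(em)$ for a sequence of triples $(N,\chi,\fm)$ with $em\to\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
We compare these statements with earlier work.
\begin{enumerate}
\item For the levels in \cite{DY} we have $e=1$ and $m\le pt/2$. So Theorem \ref{thm:main} gains a factor of about $p^2/4$ over \eqref{eq:old} even if all forms of small weight are supersingular and congruent to each other. In \cite[Remark 1.6]{LWX} it is suggested that $t$ could be replaced by a residual multiplicity, and the existence of an optimal bound is left open.
\item The radius $1$ was obtained by Roe \cite{Roe} for $p=3$ and $N=1$. Liu--Truong--Xiao--Zhao \cite[Theorem 8.12]{LTXZ2} obtained it for $p\ge11$ and $\bar\rho$ reducible and very generic at $p$, and Wang \cite{Wang} has treated non-generic reducible cases. These results do not cover supersingular $\fm$, which is our main concern. We do not use them, and we need no genericity hypothesis.
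\item On the whole annulus $0<v(T)<1$, the papers \cite{LWX,DY} give a decomposition into pieces on which the ratio stays in an interval of length $p-1$. Theorem \ref{thm:annulus} gives explicit intervals of length at most $2$.
\item We do not know whether the doubling of $m_0$ in weights $3$ and $p$ can be avoided, and we do not claim that the common difference is the smallest possible.
\end{enumerate}
\end{remark}

Here is the idea of the proof. As in \cite{DY}, we use partial modular symbols, which are exact in the coefficients. We factor $U_p$ as an isometry composed with a $\GL_2(\Z_p)$-equivariant operator $\Theta$ that does not depend on the level. Then we put $\Theta$ in a normal form, one Serre weight at a time. This yields a lower bound polygon finer than that of \cite{LWX}, whose distance from the Newton polygon is at most $m\,v(T)$.

The normal form rests on an exact evaluation of the principal minors of $\Theta$. We bound them using the representation theory of $\GL_2(\F_p)$, and we match the bound by counting zeros at integer weights. That such minors vanish at integer weights, in a way compatible with Atkin--Lehner theory, is an idea from the ghost conjecture \cite{BP2,LTXZ1,LTXZ2}. From \cite{LWX} we take the rescaling of bases by powers of $T$ and the passage from a few weights to a whole annulus.

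Summing over $\fm$ gives the following consequence.

\begin{corollary}\label{cor}
Suppose that each non-ordinary mod $p$ eigensystem in $S_{r+2}(\Gamma_0(N))$, $0\le r\le p-1$, has multiplicity one. Then (1) and (2) hold in tame level $\Gamma_0(N)$ on all of $0<v(T)<1$. On each disc the positive ratios form finitely many progressions of common difference $(p-1)^2/2$.
\end{corollary}

\section{Partial modular symbols}

Fix $\fm$, and let $k$ be the index of its disc. Throughout, $\mO\supset\mO_0$ is the ring of integers of a sufficiently large finite extension of $\Q_p$.

\begin{remark}\label{rem:factor}
A vertex of $\NP_T$ whose abscissa is constant on an annulus splits off a finite flat piece of the spectral curve, and hence of the eigencurve (see \cite[Corollary 4.3]{Bu} and the proof of \cite[Theorem 1.3]{LWX}). So (1) and (2) hold for $v(T)<R(\fm)$. Since annuli are connected, it also follows that if $\NP_T/v(T)$ is constant for a Fredholm series, then it is constant for each Fredholm factor.
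\end{remark}

We may assume that $N>1$. Indeed, let $N=1$, so that $p\ge5$. If $\fm$ is not supersingular, pass to level $2$ and use Remark \ref{rem:factor}. Otherwise choose a prime $\ell$ whose Frobenius has the same image under $\bar\rho\oplus\omega$ as a generator of tame inertia at $p$. The ratio of the eigenvalues of $\bar\rho(\mathrm{Frob}_\ell)$ is then a nontrivial $(p+1)$-st root of unity, so it differs from $\ell^{\pm1}$. Hence no form that is Steinberg at $\ell$ lifts a twist of $\bar\rho$. Passing to level $\ell$ and fixing one eigenvalue of $U_\ell$ therefore changes neither $P_\fm$ nor $m$.

\subsection{An exact functor}
Let $\Gamma=\Gamma_0(N)$, and put $\chi\mat abcd=\chi(a)$. Fix a prime $\ell_0\mid N$, and let $C\subset\mathbb P^1(\Q)$ be the set of cusps congruent to $\infty$ modulo $\ell_0$. It is stable under integral matrices $\mat abcd$ of nonzero determinant with $N\mid c$ and $(a,N)=1$. Let $\Delta^0_C$ be the module of degree zero divisors on $C$ with coefficients in $\Z_p$. The next lemma is a variant of the freeness result of \cite[\S2.3]{DY}.

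\begin{lemma}\label{lem:proj}
The $\Z_p[\Gamma]$-module $\Delta_C^0$ is finitely generated and projective.
\end{lemma}

\begin{proof}
Let $\overline{\mathcal H}$ be the Borel--Serre bordification of the upper half plane. Let $\partial$ be the union of the boundary lines indexed by $C$, and $\partial'$ the union of the others. Both are nonempty. Since $\Gamma$ has no $p$-torsion, an equivariant triangulation of $(\overline{\mathcal H},\partial)$ gives a complex $C_2\to C_1\to C_0$ of finite projective $\Z_p[\Gamma]$-modules. Its only homology is $H_1=\Delta^0_C$, so the second map is split surjective. The dual of the first map has cokernel $H^2_c(\overline{\mathcal H},\partial)\cong H_0(\overline{\mathcal H},\partial')=0$. So the first map is split injective.
\end{proof}

Let $K=\GL_2(\Z_p)$ and $K_1=1+pM_2(\Z_p)$. For an $\mO[\![K]\!]$-module $V$, consider the coinvariants $(\Delta_C^0\otimes V\otimes\chi)_\Gamma$, which are dual to the partial modular symbols with values in the dual of $V\otimes\chi$. A double coset $\coprod\Gamma\gamma_i$ acts by $x\mapsto\sum\gamma_ix$. This defines the operators $T_\ell$ for $\ell\ne p$, and an involution attached to $\mat100{-1}$. Let $H(V)$ be the $\fm$-part of the $+1$-eigenspace of this involution.

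By Lemma \ref{lem:proj}, $H$ is the tensor product with a finite projective right $\mO[\![K]\!]$-module. For each Serre weight $\sigma=\Sym^r\otimes\det^b$, $0\le r\le p-1$, choose a primitive idempotent $\idem_\sigma\in\mO[\![K]\!]$ with $\idem_\sigma\sigma\ne0$. Then, functorially in $V$,
\begin{equation}\label{eq:H}
H(V)\cong\bigoplus_\sigma(\idem_\sigma V)^{\oplus d(\sigma)},\qquad d(\sigma)=\dim H(\sigma).
\end{equation}
We use the same symbol for a representation over $\F_p$ and for its base change to a quotient of $\mO/p$. Since $\det$ is trivial on $\Gamma$, the operator $T_p$ of weight $r+2$ acts on $H(\sigma)$.

\begin{lemma}\label{lem:dich}
If $\fm$ is not supersingular, then $T_p$ is invertible on every $H(\sigma)$. If $\fm$ is supersingular, then $T_p$ is nilpotent on every $H(\sigma)$, and $d(\Sym^r\otimes\det^b)=\dim S_{r+2}(N,\chi)_{\fm(-b)}$.
\end{lemma}

\begin{proof}
The space $H(\sigma)$ is the reduction of a free $\mO$-module. By the Eichler--Shimura isomorphism for partial modular symbols (\cite[\S2]{BD}, \cite[\S2.2]{DY}), the constituents of this module in characteristic zero are one copy of those of $S_{r+2}(N,\chi)_{\fm(-b)}$, and possibly some Eisenstein systems. The latter are reducible and have unit $T_p$-eigenvalue. A cuspidal eigenform of weight between $2$ and $p+1$ and level prime to $p$ has unit $T_p$-eigenvalue exactly when its residual representation is reducible at $p$. This is due to Deligne and Fontaine \cite[Theorems 2.5 and 2.6]{Ed}.
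\end{proof}

\subsection{A factorization of $U_p$}
Let $I\subset K$ be the group of matrices that are upper triangular modulo $p$. Put $\delta=\mat100p$ and $I'=\delta^{-1}I\delta$. For an $I$-module $L$, set
\[
V^-(L)=\Ind_I^KL,\qquad V^+(L)=\Ind_{I'}^KL,
\]
where $g\in I'$ acts on $L$ as $\delta g\delta^{-1}$. By Shapiro's lemma, the map $D\otimes f\mapsto\delta D\otimes f$ induces an isomorphism
\[
w\colon H(V^+(L))\xrightarrow{\ \sim\ }H(V^-(L)),
\]
which is functorial in $L$.

For $n\ge0$ let $\xi_n$ be the character $\mat abcd\mapsto a^{k-n}d^n\bmod p$ of $I$. Let $r_n\in[0,p-2]$ be congruent to $k-2n$ modulo $p-1$, except that we replace $r_n=0$ by $r_n=p-1$ when $p\mid n$. Put
\[
\sigma_n=\Sym^{r_n}\otimes{\det}^n,\qquad\sigma_n'=\Sym^{p-1-r_n}\otimes{\det}^{n+r_n}.
\]
These two weights are distinct. There are standard exact sequences
\begin{equation}\label{eq:ses}
0\to\sigma_n\to V^+(\xi_n)\to\sigma'_n\to0,\qquad0\to\sigma'_n\to V^-(\xi_n)\to\sigma_n\to0,
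\end{equation}
which split exactly when $2n\equiv k\pmod{p-1}$.

\begin{lemma}\label{lem:Tp}
Over any quotient of $\mO/p$, both composites
\begin{align*}
&H(\sigma_n)\to H(V^+(\xi_n))\xrightarrow{\ w\ }H(V^-(\xi_n))\to H(\sigma_n),\\
&H(\sigma'_n)\to H(V^-(\xi_n))\xrightarrow{w^{-1}}H(V^+(\xi_n))\to H(\sigma'_n)
\end{align*}
equal $T_p$ up to a unit scalar.
\end{lemma}

\begin{proof}
Realize $\Sym^r$ on polynomials $f(z)$ of degree at most $r$. Then $\delta f=f(pz)\equiv f(0)$, so the first composite is the definition of $T_p$. For the second, choose $g\in\Gamma$ that is antidiagonal modulo $p$. For a character $\xi$ of $I$, let $\xi^*$ be obtained by exchanging $a$ and $d$. Then $g$ induces isomorphisms $\jmath\colon V^-(\xi)\cong V^+(\xi^*)$. Since $(\delta g)^2\in p(\Gamma\cap I)$, the map $w\jmath w\jmath$ is a unit scalar. So the second composite is the first one for the character $\xi_n^*$ and the weight $\sigma_n'$.
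\end{proof}

Now let $v(s)>-1/10$, and let $\kappa(x)=\omega(x)^k(x/\omega(x))^s$, so that $T=\exp(ps)-1$. The group $I$ acts on the space $\mathcal C$ of continuous functions on $\Z_p$ by
\[
\big(\mat abcd f\big)(z)=\kappa(a+cz)f\Big(\frac{b+dz}{a+cz}\Big).
\]
We identify $V^+(\mathcal C)$ with the space of continuous functions $\phi$ on primitive row vectors in $\Z_p^2$ that are homogeneous of weight $\kappa$. Here $1\otimes f$ is supported on the multiples of the vectors $(1,pz)$, and $\phi(1,pz)=f(z)$.

We may instead send $f$ to the function with $\phi(1,z)=f(z)$ that vanishes when the first coordinate is divisible by $p$. This map is $I$-equivariant, so it induces a $K$-equivariant map
\[
\Theta\colon V^-(\mathcal C)\to V^+(\mathcal C).
\]
The nonzero components of $\Theta(1\otimes f)$ are the functions $f(a+pz)$, for $a$ modulo $p$. Thus
\[
U_p=w\circ H(\Theta).
\]
Let $F(T,X)$ be the characteristic series of $U_p$ on $H(V^-(\mO\langle z\rangle))[1/p]$. Its coefficients are analytic functions of $s$.

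\begin{lemma}\label{lem:FP}
We have $F=P_\fm\cdot E(X)$, where $E$ is a polynomial independent of $T$ whose zeros are roots of unity. If $\fm$ is supersingular, then $E=1$.
\end{lemma}

\begin{proof}
Let $s\equiv k\pmod{p-1}$ be a positive integer. On the quotient of $\mO\langle z\rangle$ by $\Sym^s$, the operator $U_p$ is divisible by $p^{s+1}$. Overconvergent forms of slope less than $s+1$ are classical \cite{Co}. The Eisenstein eigenvalues of $U_p$ are roots of unity times $1$ or $p^{s+1}$. So the Eichler--Shimura isomorphism gives $F\equiv P_\fm E_s\pmod{p^{s+1}}$ at this weight. Here $E_s$ belongs to a fixed finite set of polynomials of the stated kind, and $E_s=1$ in the supersingular case. These integers are dense in $\Z_p$, so at each $s\in\Z_p$ we have $F=P_\fm E$ for some $E$ in that set. One $E$ occurs infinitely often, and the identity follows.
\end{proof}

\section{The local operator}

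\subsection{Some combinatorics}
We always write $n=p\nu+j$ with $0\le j<p$, and put $\lambda_n=n-\nu$. Let $y_n\in[1,p-1]$ be congruent to $k+1-2\nu-j$ modulo $p-1$. Define
\begin{equation}\label{eq:h}
h_n=\begin{cases}\lambda_n&\text{if }y_n>j,\\ \lambda_n-\frac12&\text{if }y_n=j,\\ \lambda_n-1&\text{if }y_n<j,\end{cases}
\qquad\qquad
\begin{aligned}\epsilon_n&=p\min(j,y_n)-jy_n,\\ \Sigma_n&=(p+1)\sum_{l<n}\lambda_l+\epsilon_n.\end{aligned}
\end{equation}
For example, if $p=11$ and $k=4$, the sequence $h_n$ begins $0,1,2,2,3,5,6,7,7,8,9,10$.

A \emph{pair} consists of integers $0\le a<b$ with $\lfloor a/p\rfloor=\lfloor b/p\rfloor$ and $a+b\equiv k\pmod{p-1}$. Its \emph{type} is
\[
\sigma'_a=\sigma_b=\Sym^{p-1-(b-a)}\otimes{\det}^b .
\]
Distinct pairs with the same value of $\lfloor a/p\rfloor$ have distinct types. The pair \emph{covers} $n$ if $a<n\le b$.

\begin{lemma}\label{lem:comb}
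\begin{enumerate}
\item If $(a,n)$ is a pair, then $h_n=\lambda_n-\min(1,\frac{n-a}2)$. If there is no such pair, then $h_n=\lambda_n$. Likewise $h_{n+1}=\lambda_n+\min(1,\frac{b-n}2)$ if $(n,b)$ is a pair, and $h_{n+1}=\lambda_n$ otherwise. In particular $0\le h_{n+1}-h_n\le2$.
\item The pairs covering $n$ all have the same sum $a+b$. The dimensions of their types add up to $\epsilon_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the only candidate for $a$ is $p\nu+y_n-1$. The only candidate for $b$ is $p\nu+y_{n+1}$ if $j<p-1$, and there is none if $j=p-1$. For (2), put $y=y_n$. The pairs covering $n$ are $(n-1-i,\,p\nu+y+i)$ with $\max(0,j-y)\le i<\min(j,p-y)$. Their types have dimensions $p-1+j-y-2i$, with sum
\[
\tfrac14\big((p-|j-y|)^2-(p-j-y)^2\big)=\epsilon_n.\qedhere
\]
\end{proof}

\subsection{Three lattices}
Call $s$ \emph{generic} if $v(s)>-1/10$ and $v(s-l)=v(s)$ for all $l\in\Z$. Then $\tau=v(T)=1+v(s)$ lies in $(9/10,1]$. Every weight with $9/10<\tau<1$ is generic. So is every weight with $\tau=1$ for which the residue class of $s$ is not in $\F_p$.

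Fix a generic $s$, a square root $T^{1/2}\in\mO$, and $\pi\in\mO$ with $v(\pi)=1/20$. Put
\[
u_n=\frac{T^\nu}{\nu!}\Big(\frac{z^p-z}p\Big)^\nu z^j,\qquad f_n=T^{(n+\nu)/2}\frac{z^n}{n!}.
\]
We consider the following compact modules of functions on $\Z_p$:
\[
L^+=\prod_n\mO\,\frac{T^nz^n}{n!},\qquad L=\prod_n\mO f_n,\qquad L^-=\prod_n\mO u_n .
\]
A basis of such a module always means a topological basis.

\begin{lemma}\label{lem:lat}
All three modules are stable under $I$, and $\Theta$ maps $V^-(L^-)$ to $V^+(L^+)$. Moreover:
\begin{enumerate}
\item The group $K_1$ acts trivially on $V^\pm(L^\pm)/T$.
\item Let $\mathrm{Fil}_n\subset L^-/T$ be spanned by the basis vectors of index $<n$, and $\mathrm{Fil}^n\subset L^+/T$ by those of index $\ge n$. Both filtrations are $I$-stable, with graded pieces $\xi_n$.
\item The basis $(f_n)$ identifies $L/\pi$ with $\prod_n\xi_n$ as an $I$-module. The element $T^{\lambda_n/2}u_n$ is congruent to a unit multiple of $f_n$ modulo $\pi L$.
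\end{enumerate}
\end{lemma}

\begin{proof}
The diagonal torus acts on $z^n$ by a character congruent to $\xi_n$ modulo $T$. For $b\in\Z_p$ and $c\in p\Z_p$ we have
\begin{align}
\mat1b01\frac{z^n}{n!}&=\sum_{i\le n}\frac{b^i}{i!}\,\frac{z^{n-i}}{(n-i)!},\label{eq:up}\\
\mat10c1\frac{z^n}{n!}&=\sum_{i\ge0}\binom{n+i}i\prod_{l=0}^{i-1}\big(c(s-n-l)\big)\,\frac{z^{n+i}}{(n+i)!}.\label{eq:low}
\end{align}
Note that $v(p(s-l))=\tau$ for $l\in\Z$, and $v(T^i/i!)\ge\tau$ for $i\ge1$. So $L^+$ is stable, and both $\mat1b01$ and $\mat10{pc}1$ act trivially on $L^+/T$. This proves (1) and (2) for $L^+$.

If $a^p=a$, then $u_n(a+pz)=\frac{(Tz)^\nu}{\nu!}g(pz)$, with $g\in\Z_p[z]$ and $g(0)\equiv(-1)^\nu a^j \pmod p$. The Vandermonde matrix $(a^j)$ is invertible. Hence $f\mapsto(f(a+pz))_a$ is an isomorphism $L^-\cong(L^+)^p$. In other words, $\Theta$ identifies $1\otimes L^-$ with an $I$-stable direct summand of $V^+(L^+)$. This gives the stability of $L^-$, the assertion about $\Theta$, and (1). Part (2) follows because $I$ is generated by $K_1$ and the upper triangular matrices, and the latter preserve degrees of polynomials.

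For (3) we use $v(i!)\le\frac32\lfloor i/p\rfloor$. In the basis $(f_n)$, the term with $i\ge1$ in \eqref{eq:up} has valuation at least
\[
\tfrac\tau2(i+\lfloor i/p\rfloor)-v(i!)\ \ge\ \tfrac12\big(\tau-\tfrac34\big)(i+\lfloor i/p\rfloor)\ >\ \tfrac1{20}.
\]
In \eqref{eq:low} it has valuation at least $v\binom{n+i}i+\frac\tau2(\lambda_{n+i}-\lambda_n)$. This is at least $\tau/2$, because $\lambda_{n+i}=\lambda_n$ forces $i=1$ and $p\mid n+1$.

Finally, $T^{\lambda_n/2}u_n$ is a combination of the $f_l$ with $l=n-i(p-1)$, $0\le i\le\nu$. The coefficient for $i=0$ is a unit. Put $i'=\nu-\lfloor l/p\rfloor$, so that $i'\le i-\lfloor i/p\rfloor$. For $i\ge1$ the coefficient has valuation at least
\[
\tfrac\tau2\big(i(p-1)+i'\big)-i'-v(i!)\ \ge\ \tfrac7{20}i-\tfrac{19}{20}\lfloor i/3\rfloor\ \ge\ \tfrac1{10}.\qedhere
\]
\end{proof}

Put $\mF_n=V^-(\mathrm{Fil}_n)$ and $\mG_n=V^+(\mathrm{Fil}^n)$. Let
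\[
\Theta_n\colon\mF_n\to\mG_0/\mG_n
\]
be the map induced by $\Theta$. Its source and target are free of rank $(p+1)n$ over $\mO/T$.

\begin{lemma}\label{lem:ker}
Suppose that $\Theta_{p\nu}$ and $\Theta_{p\nu+p}$ are bijective. Then $\ker\Theta_n$ contains a submodule $\bigoplus\sigma\otimes\mO/T$, where $\sigma$ runs over the types of the pairs covering $n$.
\end{lemma}

\begin{proof}
By hypothesis, $Z=\mF_{p\nu+p}\cap\Theta^{-1}\mG_{p\nu}$ maps isomorphically onto both $\mF_{p\nu+p}/\mF_{p\nu}$ and $\mG_{p\nu}/\mG_{p\nu+p}$. These modules are induced from
\[
J^-=\mathrm{Fil}_{p\nu+p}/\mathrm{Fil}_{p\nu}\quad\text{and}\quad J^+=\mathrm{Fil}^{p\nu}/\mathrm{Fil}^{p\nu+p},
\]
viewed as representations of the upper and lower Borel subgroups of $\GL_2(\F_p)$. By \eqref{eq:up} and \eqref{eq:low}, a generator of the unipotent radical acts on $J^\pm$ by a unitriangular matrix with units next to the diagonal. So $J^\pm$ is free of rank one over the group ring of the unipotent radical. It is therefore the base change of the injective hull of $\xi_{p\nu}=\xi_{p\nu+p-1}$ over $\F_p$, and its filtration comes from the socle filtration.

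Let $(a,b)$ cover $n$ and have type $\sigma=\Sym^r\otimes\det^b$. The monomial $z^i\in\sigma$ has weight $\xi_{b+i}$. This equals $\xi_{p\nu}$ only for $i=i_0:=p\nu+p-1-b$. By Frobenius reciprocity, $\Hom_K(\sigma,Z)$ is free of rank one over $\mO/T$, and a generator embeds $\sigma\otimes\mO/T$ in $Z$.

For the upper Borel subgroup, $\sigma$ is uniserial with socle spanned by $1$. So its image in the injective hull has length $r-i_0+1=a+1-p\nu$. For the lower Borel subgroup the socle is spanned by $z^r$, and the image has length $i_0+1=p\nu+p-b$. Thus our copy of $\sigma\otimes\mO/T$ lies in $\mF_{a+1}\subset\mF_n$, and $\Theta$ sends it into $\mG_b\subset\mG_n$. The types are distinct, so the sum is direct.
\end{proof}

\subsection{Principal minors}
Choose representatives $g_0,\dots,g_p$ for $K/I$, and use $g_i'=g_i\mat0110$ as representatives for $K/I'$. Let $D_n(s)$ be the determinant of the matrix of $\Theta$ on the vectors $g_i\otimes z^l$ and $g'_i\otimes z^l$ with $l<n$. It is analytic on the disc $v(s)>-1/10$.

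\begin{proposition}\label{prop:det}
For generic $s$ we have $v(D_n(s))=\tau\Sigma_n$. Moreover $\ker\Theta_n$ equals the direct sum in Lemma \ref{lem:ker}.
\end{proposition}

\begin{proof}
We may assume $n\ge1$. Let $Y$ be the set of positive integers congruent to $k+1-n$ modulo $p-1$, and let $t_0$ be its least element. Write $x_+=\max(x,0)$, and put
\[
\varphi(t)=(pn-t)_+-(n-t)_+,\qquad\mu(t)=\varphi(t)-\varphi(pt)=\big(pn-t-(p+1)(n-t)_+\big)_+ .
\]
We compare $D_n$ with the polynomial
\[
G_n(s)=\prod_{t\in Y}\big(p(s-n+1-t)\big)^{\mu(t)}.
\]

\emph{Step 1: $G_n$ divides $D_n$.} Let $s\ge n-1$ be an integer. Then the $(i',i)$ block of our matrix is $J_{i'i}$ times the upper left $n\times n$ corner of $\Sym^s(\delta (g'_{i'})^{-1}g_i)$. Here $J_{i'i}$ is the value of $\omega^{k-s}$ at the upper left entry of $(g'_{i'})^{-1}g_i$ if $i'\ne i$, and $J_{ii}=0$.

If $s=n-1+t$ with $t\in Y$, then $J$ is the all-ones matrix minus the identity. The contribution of the all-ones matrix factors through $\Sym^s$, so it has rank at most $n+t$. The contribution of the identity consists of $p+1$ truncations of $z^l\mapsto(pz)^{s-l}$, each of rank $(n-t)_+$. So the corank is at least $\mu(t)$, and $D_n$ vanishes to at least this order.

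\emph{Step 2: the degree of $G_n$ is $\Sigma_n$.} Let $\beta$ be the function of period $p-1$ with $\beta(x)=|x|(p-1-|x|)$ for $|x|\le p-1$. For real $x\ge0$, summing an arithmetic progression gives
\[
\Phi(x):=\sum_{t\in Y}(x-t)_+=\frac{(x-t_0)(x-t_0+p-1)+\beta(x-t_0)}{2(p-1)}.
\]
Since $t_0\equiv y_n+\nu\pmod{p-1}$, we obtain
\begin{align*}
\deg G_n&=\Phi(pn)-(p+1)\Phi(n)+p\,\Phi(n/p)\\
&=\frac{p^2-1}{2p}n^2+\frac p{2(p-1)}\big(\beta(j/p-y_n)-\beta(j-y_n)\big)\\
&=(p+1)\,\frac{(p-1)n^2-j(p-j)}{2p}+\epsilon_n .
\end{align*}
The last fraction equals $\sum_{l<n}\lambda_l$.

\emph{Step 3: $v(D_n)=v(G_n)$ at $s=n-1$.} At this weight there is no truncation in Step 1. So $v(D_n)=(p+1)\binom n2+n\,v(\det J)$. If $t_0=p-1$, then $\det J=-p$. Otherwise $J\overline J^{\,t}=p$ by orthogonality of characters, so the elementary divisors of $J$ are $1$ and $p$. Modulo $p$, the columns of $J$ are the $t_0$-th powers of the $p+1$ linear forms on $\mathbb P^1(\F_p)$, which span a space of dimension $t_0+1$. In both cases $v(\det J)=p-t_0$.

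On the other hand, $t\in Y$ if and only if $pt\in Y$. So the sum for $G_n$ telescopes:
\[
v(G_n(n-1))=\sum_{t\in Y}(1+v(t))\mu(t)=\sum_{t\in Y}\sum_{i\ge0}\mu(p^it)=\sum_{t\in Y}\varphi(t).
\]
This equals $\Phi(pn)-\Phi(n)=(p+1)\binom n2+n(p-t_0)$, as required.

\emph{Step 4: conclusion.} Let $s$ be generic. Passing to the bases of $L^-$ and $L^+$, we get an integral matrix that lifts $\Theta_n$. The valuation of its determinant is
\begin{equation}\label{eq:excess}
v(D_n(s))-\tau\Sigma_n+\tau\epsilon_n .
\end{equation}
By Step 2, $v(G_n(s))=\tau\Sigma_n$. Suppose we know that \eqref{eq:excess} is at least $\tau\epsilon_n$ for all generic $s$. By the maximum principle, the analytic function $D_n/G_n$ is then bounded by $1$ on the open disc $v(s)>-1/10$. It has absolute value $1$ at $s=n-1$, hence everywhere on this disc. So \eqref{eq:excess} equals $\tau\epsilon_n$.

The supposition is clear when $p\mid n$, since then $\epsilon_n=0$. So all the maps $\Theta_{p\nu}$ are bijective. The supposition for general $n$ now follows from Lemma \ref{lem:ker}. Finally, a larger kernel would make \eqref{eq:excess} exceed $\tau\epsilon_n$.
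\end{proof}

\subsection{A normal form}
By Lemma \ref{lem:lat} we have $V^\pm(L)/\pi=\prod_nV^\pm(\xi_n)$. Call $(n,\sigma)$ an \emph{index} if $\sigma\in\{\sigma_n,\sigma'_n\}$. We give $(n,\sigma_n)$ the \emph{slope} $h_n$, and $(n,\sigma'_n)$ the slope $h_{n+1}$. A basis $(v^\pm_{n,\sigma})_n$ of $\idem_\sigma V^\pm(L)$ is \emph{adapted} if $v_{n,\sigma}^\pm$ lies in $V^\pm(\xi_n)$ modulo $\pi$.

\begin{proposition}\label{prop:normal}
Let $s$ be generic. There are adapted bases in which $\Theta\colon\idem_\sigma V^-(L)\to\idem_\sigma V^+(L)$ is a direct sum of blocks $T^hM$. Here $M\in\GL_1(\mO)$ or $\GL_2(\mO)$, and the indices in the block have slope $h$.

A block of size two has indices $(a,\sigma_a')$ and $(b,\sigma_b)$, in this order, with $h_a<h<h_{b+1}$. If $h\in\Z$, then $M_{11}$ is a unit. If $h\notin\Z$, then $M_{11}\equiv M_{22}\equiv0\pmod\pi$. Every index of non-integral slope lies in a block of size two.
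\end{proposition}

\begin{proof}
For each index, choose a vector in the span of the $g_i\otimes u_n$ whose image generates $\idem_\sigma V^-(\xi_n)$, and apply $\idem_\sigma$ to it. Do the same in $V^+(L^+)$. The matrix $Q$ of $\Theta$ on these vectors is integral. By Lemma \ref{lem:lat}(3), multiplying the vectors by $T^{\lambda_n/2}$ and $T^{-\lambda_n/2}$ respectively gives adapted bases. In them $\Theta$ has the matrix $(T^{(\lambda_l+\lambda_n)/2}Q_{ln})$.

By Proposition \ref{prop:det}, the corner of $Q$ formed by the indices $<n$ is invertible, unless a pair of type $\sigma$ covers $n$. In that case its kernel modulo $T$ is free of rank one. Gaussian elimination therefore writes $Q=\mathsf{LDU}$, with $\mathsf L$ and $\mathsf U$ integral and lower and upper unitriangular. The matrix $\mathsf D$ is a direct sum of units and of one invertible block $\mat{\gamma T}{*}{*}{*}$, with $\gamma\in\mO$, for each pair $(a,b)$ of type $\sigma$. After rescaling, this block becomes
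\begin{equation}\label{eq:block}
T^{\lambda_a}\begin{pmatrix}\gamma T&\eta\,T^{(b-a)/2}\\ \eta'\,T^{(b-a)/2}&*\,T^{b-a}\end{pmatrix},\qquad\eta,\eta'\in\mO^\times,
\end{equation}
and the $(l,n)$ entries of $\mathsf L$ and $\mathsf U$ are multiplied by $T^{|\lambda_l-\lambda_n|/2}$.

\emph{We claim that $\gamma$ is a unit if $b-a\ge2$.} The full map $\Theta$ on $V^-(L)$ is a direct sum of $\dim\sigma$ copies of its $\idem_\sigma$-part, for all $\sigma$. By \eqref{eq:block} and Lemma \ref{lem:comb}(1), each of its minors of size $i$ has valuation at least $\tau$ times the sum of the $i$ smallest slopes, counted with these multiplicities. Take $n=a+1$ and $i=(p+1)n$. All pairs covering $n$ have length at least $b-a\ge2$, so this sum is $\Sigma_n$ by Lemma \ref{lem:comb}.

By the Cauchy--Binet formula, the leading principal minor of size $i$, taken modulo $\pi T^{\Sigma_n}$, is unchanged up to a unit by changes of basis that respect $\prod_lV^\pm(\xi_l)$ modulo $\pi$. In the bases given by the $f_l$, this minor is $D_n(s)$, which has valuation $\tau\Sigma_n$. In the present bases it is a unit times $T^{\Sigma_n}\prod\gamma^{\dim\sigma}$, the product being over the pairs covering $n$. This proves the claim.

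If $b-a\le2$, the block \eqref{eq:block} now has the required form. If $b-a\ge3$, row and column operations that are trivial modulo $T^{1/2}$ make it diagonal, with entries of valuations $\tau(\lambda_a+1)$ and $\tau(\lambda_b-1)$.

It remains to absorb the rescaled $\mathsf L$ and $\mathsf U$ into the bases. They are trivial modulo $\pi$, except possibly for entries joining $n-1$ and $n$ with $p\mid n$. Such entries exist only if $\xi_{n-1}=\xi_n^*$. In that case $\sigma'_{n-1}=\sigma_n$ and $\sigma_{n-1}=\sigma'_n$, the sequences \eqref{eq:ses} do not split, and $h_{n-1}<h_n<h_{n+1}$.

For $\sigma=\sigma_n$, the two indices are blocks of size one in $\mathsf D$, both of slope $\lambda_n$. We move the two exceptional entries into $\mathsf D$. This creates a block of size two with $M_{11}$ a unit.

For $\sigma=\sigma'_n$ we show that the exceptional entries vanish modulo $\pi$. Absorb them into the bases, so that $\Theta$ has the stated block form. Modulo $\pi$, the basis vectors of $V^+(L)$ of slope $<h_n$ span the image of $V^+(L)\cap T^{1/2-h_n}\Theta V^-(L)$, which is $K$-stable. The projection of this span to $V^+(\xi_n)$ is killed by $\idem_{\sigma_n}$, since $(n-1,\sigma_n)$ and $(n,\sigma_n)$ have slope $h_n$. The socle of $V^+(\xi_n)$ is $\sigma_n$, so the projection is zero. Thus the entry of $\mathsf L$ vanishes modulo $\pi$.

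Similarly, the basis vectors of $V^-(L)$ of slope $>h_n$ span the image of $\Theta^{-1}(T^{h_n+1/2}V^+(L))$ modulo $\pi$. Its projection to $V^-(\xi_{n-1})$, whose socle is again $\sigma_n$, is zero for the same reason. So the entry of $\mathsf U$ vanishes too, and the bases are adapted.
\end{proof}

\section{Estimates of the Newton polygon}

Write
\[
F(T,X)=\sum_ic_i(T)X^i,\qquad c_i(T)=\sum_lc_{i,l}T^l .
\]
By Lemma \ref{lem:FP}, $F$ is defined on the whole weight disc and the $c_{i,l}$ are integral. Let $\LB$ be the convex polygon starting at the origin in which each index $(n,\sigma)$ contributes its slope with multiplicity $d(\sigma)$. Put
\[
i_n=\sum_{l<n}\big(d(\sigma_l)+d(\sigma'_l)\big).
\]
Call $n$ \emph{flat} if $h_n=h_{n+1}$. Then $h_n=\lambda_n$ is an integer, by Lemma \ref{lem:comb}.

\begin{proposition}\label{prop:touch}
Let $s$ be generic. Then $v(c_i(T))\ge\tau\LB(i)$ for all $i$.
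\begin{enumerate}
\item If $\fm$ is not supersingular, equality holds at every vertex of $\LB$.
\item If $\fm$ is supersingular, equality holds at $i_n$ whenever $h_n\in\Z$. It fails at every other $i$ that is not in an interval $[i_n,i_{n+1}]$ with $n$ flat.
\item If $n$ is not flat and $i=i_n+d(\sigma_n)$, then $c_i(T)/T^{\LB(i)}$ is congruent modulo $\pi$ to a unit times $\det(T_p\mid H(\sigma'_n))$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:H} and Proposition \ref{prop:normal}, the modules $H(V^\pm(L))$ are graded by slope. In slope $h$ we have $H(\Theta)=T^hM_h$, with $M_h$ invertible. Since $w$ is integral, the inequality follows from $F=\det(1-XH(\Theta)w)$. By functoriality, $w$ respects the decomposition into the modules $H(V^\pm(\xi_n))$ modulo $\pi$.

Fix a value $h$ of the sequence $(h_n)$. Let $\Pi_<$, $\Pi_=$ and $\Pi_>$ be the projections to slopes $<h$, $=h$ and $>h$, and let $i$ be the rank of $\Pi_<$. Replace $X$ by $T^{-h}X$, and multiply each row of slope $h'<h$ by $T^{h-h'}$. This shows that
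\begin{equation}\label{eq:lead}
T^{hi-\LB(i)}F(T,T^{-h}X)
\end{equation}
is congruent modulo $\pi$ to a unit times $X^i$ times the determinant of the map
\[
x\mapsto(\Pi_<wx,\ \Pi_=x-XM_h\Pi_=wx)\qquad\text{on }\ker\Pi_>.
\]
No $n$ satisfies $h_n<h<h_{n+1}$, so the first component is surjective. On its kernel put $A=\Pi_=$ and $B=\Pi_=w$. Then \eqref{eq:lead} is congruent to a unit times
\[
X^i\det(A-XM_hB).
\]
The kernel is a direct sum of terms of three kinds. Lemma \ref{lem:Tp} computes $A$ and $B$ on them, up to unit scalars.
\begin{itemize}
\item If $h_a<h=h_{a+1}$, we have $w^{-1}H(\sigma'_a)$, with $A=T_p$ and $B=1$.
\item If $h_b=h<h_{b+1}$, we have $H(\sigma_b)$, with $A=1$ and $B=T_p$.
\item If $h_n=h=h_{n+1}$, we have $H(V^+(\xi_n))$, with $A=1$ and $B=w$.
\end{itemize}
Each kind occurs at most once. (A flat $n$ has $0<j<p-1$ and $2n\equiv k$, so two flat integers cannot be consecutive.) Taking the constant term $\det A$ gives (3).

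Now reduce modulo the maximal ideal. The monomials that survive in \eqref{eq:lead} are exactly the cases of equality on the side of $\LB$ of slope $h$. If $\fm$ is not supersingular, then $A$ and $B$ are invertible by Lemma \ref{lem:dich}. This proves (1).

If $\fm$ is supersingular, we put $T_p$ in strictly triangular form, and see that the determinant is unchanged when $T_p$ is replaced by $0$. Let $h\in\Z$. The first two kinds then contribute a nonzero multiple of $X^{d(\sigma'_a)}$. When they are joined by a block $M$ of size two, this uses $M_{11}\ne0$. The third kind contributes a polynomial of degree $i_{n+1}-i_n$ with nonzero constant term. If $h\notin\Z$, then $M_{11}=0$, and the determinant vanishes as soon as the side has positive length. This proves (2).
\end{proof}

We now spread this over the whole annulus. Call $[n,n']$ a \emph{segment} if $n<n'$ are consecutive elements of $\{l:h_l\in\Z\}$. By \eqref{eq:h}, either $n'=n+1$, or the numbers $h_l-h_n$ for $n\le l\le n'$ are
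\begin{equation}\label{eq:long}
(0,\tfrac12,1),\ (0,\tfrac12,2)\text{ or }(0,\tfrac32,2)\ \text{ if }p\ge5,\qquad(0,\tfrac12,\tfrac32,2)\ \text{ if }p=3.
\end{equation}
In the cases \eqref{eq:long}, consecutive integers in $[n,n'-1]$ form pairs. So the Serre weights that occur are twists of $\Sym^1$ and $\Sym^{p-2}$. In all cases $h_{n'}-h_n\le2$.

\begin{theorem}\label{thm:annulus}
The inequality of Proposition \ref{prop:touch}, and its parts (1) and (2), hold for all $T$ with $0<\tau=v(T)<1$. Consequently, on this annulus:
\begin{enumerate}
\item If $\fm$ is not supersingular, the Newton polygon of $F$ is $v(T)\LB$.
\item If $\fm$ is supersingular, $\mX_\fm$ is a disjoint union of finite flat pieces indexed by the segments $[n,n']$. Such a piece accounts for $i_{n'}-i_n$ slopes. Their ratios lie in $(h_n,h_{n'})$, or equal $h_n$ if $n$ is flat.
\end{enumerate}
\end{theorem}

\begin{proof}
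On the circle $v(T)=1$, the Gauss norm of $c_i$ is attained at a generic weight. Hence
\begin{equation}\label{eq:coef}
v(c_{i,l})+l\ge\LB(i)\qquad\text{for all }l.
\end{equation}
For $0<\tau<1$ this gives $v(c_i(T))\ge\tau\LB(i)$, with equality exactly when $\LB(i)\in\Z$ and $c_{i,\LB(i)}$ is a unit. This condition does not involve $T$, so it can be tested at a generic weight with $\tau<1$. The remaining assertions follow by convexity and Remark \ref{rem:factor}.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\fm$ is not supersingular, then $R(\fm)=1$ by Theorem \ref{thm:annulus} and Lemma \ref{lem:FP}. So let $\fm$ be supersingular. Then $F=P_\fm$, and $c_{i,l}\in\mO_0$. Let $\UB$ be the polygon obtained from $\LB$ by taking the chord over $[i_n,i_{n'}]$ for every segment $[n,n']$. By Theorem \ref{thm:annulus}, $\NP_T$ lies between $\tau\LB$ and $\tau\UB$. We claim that
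\begin{equation}\label{eq:gap}
\UB(i)-\lfloor\LB(i)\rfloor\le m\qquad\text{for all }i.
\end{equation}

A convex polygon with slopes $\alpha_l$ of multiplicities $d_l$ has maximal distance
\[
\max_\alpha\ \min\Big(\sum_l d_l(\alpha-\alpha_l)_+,\ \sum_l d_l(\alpha_l-\alpha)_+\Big)
\]
from its chord. This is nondecreasing in each $d_l$, and $d(\sigma)\le m_0$ by Lemma \ref{lem:dich}. On a segment with $n'=n+1$, the values $\LB(i)$ are integers, and the distance is at most $m_0(h_{n+1}-h_n)/2\le m_0$.

The segments in \eqref{eq:long} contribute nothing unless $m=2m_0$. For $p\ge5$ their distance is at most $5m_0/4$, and $\frac54m_0+\frac12\le2m_0$. For $p=3$ the slopes $0,\frac12,\frac32,2$ have multiplicities $d,2d',2d,d'$, where $d=d(\sigma_n)$ and $d'=d(\sigma'_n)$. So the chord has integral slope, and the distance is $d+d'\le2m_0$. This proves \eqref{eq:gap}.

Let $i_n<i<i_{n'}$ for a segment with $n$ not flat. By Proposition \ref{prop:touch}(2) at $\tau=1$, the inequality \eqref{eq:coef} is strict. Valuations on $\mO_0$ lie in $\frac1e\Z$. So if $c_{i,l}$ is not a unit, then
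\[
v(c_{i,l})\ge\big(\lfloor\LB(i)\rfloor-l\big)_++1/e .
\]
Now let $\tau<1$ and $\tau\le1/(em)$. For such a coefficient, \eqref{eq:gap} gives
\[
v(c_{i,l}T^l)\ge\tau\lfloor\LB(i)\rfloor+1/e\ge\tau\UB(i).
\]
Let $\bar c_i$ be the reduction of $c_i$ modulo the maximal ideal of $\mO_0$. We have shown that
\[
\min\big(v(c_i(T)),\tau\UB(i)\big)=\tau\min\big(\ord_T\bar c_i,\UB(i)\big).
\]
This also holds for the remaining $i$, where $\LB(i)=\UB(i)$. Therefore $\NP_T=\tau\overline{\NP}$, where $\overline{\NP}$ is the $T$-adic Newton polygon of $\sum\bar c_iX^i$. This proves the bound on $R(\fm)$. Assertions (1) and (2) follow from Remark \ref{rem:factor}.

For the progressions we follow the argument of \cite[Theorem 1.5]{LWX} and \cite[Theorem B]{BP1}. Let $\mathrm{mult}_\fm(\alpha)$ be the multiplicity of the ratio $\alpha>0$. Write $c=p^a(p-1)$, and choose an integer $r\ge0$ with $(r+1)c>\alpha$. Let $\psi$ have conductor $p^{a+2}$ and tame part $\omega^{k-r}$. The weight $x^r\psi(x)$ has $v(T)=1/c$, so it lies in the range just treated. The number $m$ is the same for all twists of $\fm$.

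Forms of slope $<r+1$ in this weight are classical \cite{Co}. The Atkin--Lehner operator at $p$ twists the eigenvalues away from $p$ by $\psi^{-1}$, and replaces a slope $x$ by $r+1-x$. Applying this with $r$ and then with $r+1$ gives
\[
\mathrm{mult}_\fm(\alpha)=\mathrm{mult}_{\fm(r-k)}\big((r+1)c-\alpha\big)=\mathrm{mult}_{\fm(1)}(\alpha+c).
\]
Since $\fm(p-1)=\fm$, the multiplicities have period $(p-1)c$.
\end{proof}

Twisting by $(p-1)/2$ permutes the systems $\fm$ over a given disc. This gives the common difference in Corollary \ref{cor}, where $e=1$, $m\le1$ and $c=p-1$.

\section{Optimality of the radius}

\subsection{An upper bound}

\begin{proposition}\label{prop:upper}
Suppose that $\fm$ is supersingular and occurs in $S_{r+2}(N,\chi)$, with $2\le r\le p-3$. Let $\theta$ be the valuation of $\det(T_p\mid S_{r+2}(N,\chi)_\fm)$. If $\theta<1/20$, then $R(\fm)\le\theta$.
\end{proposition}

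\begin{proof}
Here $k=r$, so $h_r=r-1$, $h_{r+1}=r+1$ and $\sigma'_r=\Sym^r$. Put $i=i_r+d(\sigma_r)$. By Proposition \ref{prop:touch}(3), we have $v(c_i(T))=\tau\LB(i)+\theta$ whenever $9/10<\tau<1$. Hence $v(c_{i,\LB(i)})=\theta>0$, and \eqref{eq:coef} gives $\ord_T\bar c_i\ge\LB(i)+1$.

The slopes of $\LB$ are at most $r-1$ to the left of $i$, and at least $r+1$ to its right. So all the points $(l,\ord_T\bar c_l)$ lie on or above the line of slope $r$ through $(i,\LB(i)+1)$. Thus $\overline{\NP}(i)\ge\LB(i)+1$. On the other hand, for each rational $\tau\in(\theta,1)$ there is a weight with $v(T)=\tau$ and
\[
v(c_i(T))\le\tau\LB(i)+\theta<\tau\overline{\NP}(i).
\]
At this weight $\NP_T\ne\tau\overline{\NP}$.
\end{proof}

\subsection{Forms of small slope}
We produce small values of $\theta$ by the Taylor--Wiles method \cite{DDT}. We start from a supersingular system $\fm_0$ in $S_{r+2}(N_0,\chi_0)$ of one of two kinds.
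\begin{enumerate}
\item[(a)] Let $p\ge11$. Choose an imaginary quadratic field other than $\Q(\sqrt{-3})$ in which $p$ is inert, of discriminant $-N_0$ and character $\chi_0$. Take the CM form of weight $5$ attached to an unramified Hecke character with $(\alpha)\mapsto\alpha^4$.
\item[(b)] Let $p=59$ and $N_0=1$. Take the cusp form of weight $16$, which is not ordinary \cite{BC}.
\end{enumerate}
In case (b) we have $m=1$. Indeed, by \cite[Theorem 2.6]{Ed}, the only weights up to $60$ in which a twist of $\fm_0$ can occur are $16$ and $46$. The first space has dimension one. On the second, a computation with the basis $\Delta^iE_4^{10-3i}E_6$, $1\le i\le3$, shows that the characteristic polynomial of $T_2$ is
\[
(X+12)(X^2+7X+29)\pmod{59}.
\]
This polynomial has no repeated root.

In both cases $p+1\nmid2(r+1)$. So $\bar\rho$ remains absolutely irreducible over $\Q_p(\zeta_p)$, and hence over $\Q(\zeta_p)$. We take $\mO_0$ unramified over $\Z_p$, with residue field $\F$ containing the eigenvalues of $\bar\rho$.

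Let $Q$ be a finite set of primes $\ell\nmid N_0$ such that $\ell\equiv1\pmod{p^n}$ and $\bar\rho(\mathrm{Frob}_\ell)$ has distinct eigenvalues. Choosing one of these eigenvalues for each $U_\ell$ gives a system $\fm_Q$ of level $N=N_0\prod\ell$. Let $G_\ell$ be the largest quotient of $(\Z/\ell)^\times$ of $p$-power order. Put $G_Q=\prod G_\ell$, and let $\chi_Q$ be the tautological character with values in $\mO_0[G_Q]$.

Let $M_Q$ be the module $H(\Sym^r)$ formed with $\fm_Q$ and the character $\chi_0\chi_Q$. It is free over $\mO_0[G_Q]$ by Lemma \ref{lem:proj}. No form that is Steinberg at some $\ell\in Q$ lifts $\bar\rho$. So specializing at the trivial character shows that the rank is $\mu=\dim S_{r+2}(N_0,\chi_0)_{\fm_0}$. The same argument applies to every Serre weight. Hence, for every character $\psi$ of $G_Q$, the triple $(N,\chi_0\psi,\fm_Q)$ has the same $m$ as $\fm_0$.

Let $\T_Q$ be the local $\mO_0[G_Q]$-algebra of endomorphisms of $M_Q$ generated by the Hecke operators at the primes not dividing $N$, including $T_p$.

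\begin{lemma}\label{lem:TW}
There is an integer $q\ge1$ such that, for every $n\ge1$, we can choose $Q$ with $|Q|=q$ so that the tangent space of $\T_Q/(p,T_p)$ has dimension less than $q$.
\end{lemma}

\begin{proof}
Let $\mathrm{Sel}_Q\subset H^1(\Q,\ad^0\bar\rho)$ consist of the classes that are unramified outside $Q\cup\{p\}$ and trivial at $p$. The dual Selmer group $\mathrm{Sel}^*_Q\subset H^1(\Q,\ad^0\bar\rho(1))$ consists of the classes that are unramified outside $p$ and trivial at $Q$. Since $H^0(\Q_p,\ad^0\bar\rho)=0$, Wiles's formula \cite[\S2.3]{DDT} reads
\[
\dim\mathrm{Sel}_Q-\dim\mathrm{Sel}^*_Q=|Q|-1.
\]
Put $q=\dim\mathrm{Sel}^*_\emptyset$, so that $q\ge1$. Because $\bar\rho$ is absolutely irreducible over $\Q(\zeta_p)$, every nonzero class in $\mathrm{Sel}^*_\emptyset$ is nontrivial at some prime $\ell$ of the kind allowed in $Q$ (see the proof of \cite[Theorem 2.49]{DDT}). So we can arrange that $|Q|=q$ and $\mathrm{Sel}^*_Q=0$. Then $\dim\mathrm{Sel}_Q=q-1$.

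Let $\rho$ be the Galois representation over $\T_Q$. A tangent vector $\T_Q/(p,T_p)\to\F[\varepsilon]$ turns $\rho\otimes\chi_Q^{-1/2}$ into a deformation with fixed determinant, and so gives a class in $H^1(\Q,\ad^0\bar\rho)$. Inertia at $\ell\in Q$ acts in $\rho$ by $1\oplus\chi_Q$. So the class determines the specialization of $\chi_Q$, and then the tangent vector itself. Inertia at the primes dividing $N_0$ acts through a group of order $2$, so the class is unramified there.

At $p$ we use Fontaine--Laffaille theory \cite{FL}, which applies because $r+1\le p-2$. Let $x$ generate the filtration step of the Fontaine--Laffaille module. As $\bar\rho$ is irreducible at $p$, the vectors $x$ and $x'=\phi_{r+1}(x)$ form a basis. The module is determined by the relation $\phi(x')=ax'-bx$. Here $b$ is fixed by the determinant, and $a$ is the trace of crystalline Frobenius, which is a unit multiple of $T_p$ \cite{Sc}. Since the tangent vector kills $T_p$, the deformation is trivial at $p$. So the tangent space embeds in $\mathrm{Sel}_Q$.
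\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Choose $Q=\{\ell_1,\dots,\ell_q\}$ as in Lemma \ref{lem:TW}, and let $1+Y_i$ be a generator of $G_{\ell_i}$. Let $(Y)$ be the ideal generated by the $Y_i$.

(1) In case (b) we have $\mu=1$, so $\T_Q=\mO_0[G_Q]$. By the lemma, $T_p$ has a nonzero linear term in some $Y_i$ modulo $p$. Put $\ell=\ell_i$, and let $\psi$ be a faithful character of $G_\ell$. Then $e=\frac{58}{59}|G_\ell|$, and $\psi(T_p)$ has valuation $1/e$. The corresponding eigenform is old at the other primes of $Q$. So it defines a system $\fm$ of level $\ell$ and character $\psi$, with $m=1$ and $\theta=1/e<1/20$. Theorem \ref{thm:main} and Proposition \ref{prop:upper} give $R(\fm)=1/e$.

Now let $\fm'$ be the system of level $\Gamma_0(\ell^2)$ that agrees with $\fm_0$ away from $\ell$ and has $a_\ell=0$. A form lifting a twist of $\bar\rho$, with nebentypus trivial at $\ell$, is a principal series at $\ell$ \cite[Lemma 2.44]{DDT}. Its two characters are distinguished by their residual Frobenius eigenvalues. On inertia they are $\eta^{-1/2}$ and $\eta^{1/2}$ for a character $\eta$ of $G_\ell$. Each such form contributes one line with $U_\ell=0$ in level $\ell^2$.

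Twisting by $\eta^{1/2}$ therefore matches these lines with the eigenforms of level $\ell$, character $\eta$ and the chosen residual $U_\ell$-eigenvalue, in every weight. It follows that $\fm'$ has $m=|G_\ell|$. It also follows that $P_{\fm'}$ is the product of the series for the various $\eta$, with $X$ rescaled by roots of unity. By Remark \ref{rem:factor},
\[
R(\fm')\le R(\fm)=\frac{59}{58\,|G_\ell|}.
\]
Since $|G_\ell|\ge p^n$, this proves (1).

(2) Consider case (a). For $t\le p^n$ put $B=\F[Y_1,\dots,Y_q]/(Y)^t$, and let $\overline M$ be the cokernel of $T_p$ on $M_Q\otimes B$. It is generated by $\mu$ elements, and it is killed by the $\mu t$-th power of the maximal ideal of $\T_Q/(p,T_p)$. So Lemma \ref{lem:TW} gives $\dim\overline M\le\mu(\mu t)^{q-1}$.

Suppose that $\det T_p=0$ in $B$. Then every $b\in B$ that annihilates $\overline M$ satisfies $b^\mu=0$, so it lies in $(Y)^{\lceil t/\mu\rceil}$. Hence $\mu\dim\overline M\ge(t/\mu)^q/q!$. The two bounds are incompatible for some $t$ depending only on $\mu$ and $q$. Thus $\det T_p$ is nonzero modulo $p$ and $(Y)^t$ for all large $n$.

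By compactness, these determinants converge modulo $p$, along a subsequence of $n$, to a nonzero series $D\in\F[\![Y_1,\dots,Y_q]\!]$. Choose powers $1=b_1<b_2<\dots<b_q$ of $p$ that increase so fast that $D(Z^{b_1},\dots,Z^{b_q})\ne0$. Let $C$ be the order of this series in $Z$. Let $\zeta$ be a primitive $p^n$-th root of unity, and define $\psi$ by $\psi(1+Y_i)=\zeta^{b_i}$. For large $n$ in the subsequence, the triple $(N,\chi_0\psi,\fm_Q)$ has $e=p^{n-1}(p-1)$ and $\theta=C/e<1/20$. Proposition \ref{prop:upper} gives $R(\fm_Q)\le C/e$. Since $m$ does not depend on $n$, we may take $C_p=Cm$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BD} J.~Bella\"iche and S.~Dasgupta, \emph{The $p$-adic $L$-functions of evil Eisenstein series}, Compos. Math. 151 (2015).

\bibitem{BP1} J.~Bergdall and R.~Pollack, \emph{Arithmetic properties of Fredholm series for $p$-adic modular forms}, Proc. Lond. Math. Soc. 113 (2016).

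\bibitem{BP2} J.~Bergdall and R.~Pollack, \emph{Slopes of modular forms and the ghost conjecture}, Int. Math. Res. Not. (2019).

\bibitem{Bu} K.~Buzzard, \emph{Eigenvarieties}, in: $L$-functions and Galois representations, Cambridge Univ. Press, 2007.

\bibitem{BC} K.~Buzzard and F.~Calegari, \emph{A counterexample to the Gouv\^ea--Mazur conjecture}, C. R. Math. Acad. Sci. Paris 338 (2004).

\bibitem{BK} K.~Buzzard and L.~J.~P.~Kilford, \emph{The $2$-adic eigencurve at the boundary of weight space}, Compos. Math. 141 (2005).

\bibitem{Co} R.~Coleman, \emph{Classical and overconvergent modular forms}, Invent. Math. 124 (1996); \emph{Classical and overconvergent modular forms of higher level}, J. Th\'eor. Nombres Bordeaux 9 (1997).

\bibitem{CM} R.~Coleman and B.~Mazur, \emph{The eigencurve}, in: Galois representations in arithmetic algebraic geometry, Cambridge Univ. Press, 1998.

\bibitem{DDT} H.~Darmon, F.~Diamond and R.~Taylor, \emph{Fermat's Last Theorem}, in: Current developments in mathematics 1995, International Press.

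\bibitem{DY} H.~Diao and Z.~Yao, \emph{The Halo conjecture for $\GL_2$}, arXiv preprint, February 2023.

\bibitem{Ed} B.~Edixhoven, \emph{The weight in Serre's conjectures on modular forms}, Invent. Math. 109 (1992).

\bibitem{FL} J.-M.~Fontaine and G.~Laffaille, \emph{Construction de repr\'esentations $p$-adiques}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem{LTXZ1} R.~Liu, N.~X.~Truong, L.~Xiao and B.~Zhao, \emph{A local analogue of the ghost conjecture of Bergdall--Pollack}, arXiv:2206.15372.

\bibitem{LTXZ2} R.~Liu, N.~X.~Truong, L.~Xiao and B.~Zhao, \emph{Slopes of modular forms and geometry of eigencurves}, arXiv:2302.07697.

\bibitem{LWX} R.~Liu, D.~Wan and L.~Xiao, \emph{The eigencurve over the boundary of weight space}, Duke Math. J. 166 (2017).

\bibitem{Roe} D.~Roe, \emph{The $3$-adic eigencurve at the boundary of weight space}, Int. J. Number Theory 10 (2014).

\bibitem{Sc} A.~J.~Scholl, \emph{Motives for modular forms}, Invent. Math. 100 (1990).

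\bibitem{Wang} L.~Wang, \emph{The local and global ghost theorems in the non-generic case}, arXiv:2609.16714.

\end{thebibliography}

\end{document}
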